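\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\quadra}{\mathcal{Q}}
\newcommand{\tree}{\mathcal{T}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\area}{\operatorname{area}}

\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}
\title{Diffusion rate of windtree models with many obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fougeron identified the diffusion rate of a generic periodic windtree model,
with $n$ right-angled obstacles and $p$ concave corners per period, as the top
Lyapunov exponent of $\quadra(1^{4n+p},-1^p)$. He observed numerically that it
approaches the Brownian value $1/2$ as $n$ grows. We prove this convergence for
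every fixed $p$, with an explicit rate.
\end{abstract}
\maketitle

\section{Introduction.}

In the windtree model of P.~and T.~Ehrenfest \cite{Ehr}, a particle travels
through the plane and is reflected by parallel rectangular obstacles. Hardy and
Weber \cite{HW} began the study of its periodic version. The speed at which a
trajectory $\phi_t(x)$ escapes is measured by its \emph{diffusion rate}
$$\limsup_{t\to\infty}\frac{\log d(x,\phi_t(x))}{\log t},$$
which would be $1/2$ for a Brownian path. With one rectangle per period,
Delecroix, Hubert and Leli\`evre \cite{DHL} found the rate $2/3$. Delecroix and
Zorich \cite{DZ} computed it for one symmetric right-angled obstacle.

Fougeron \cite{Fou} treated several obstacles without symmetry. Let
$\mathcal B_n(k_1,\dots,k_n)$ be the family of $\Z^2$-periodic tables with $n$
obstacles per period, with horizontal and vertical sides, where the $i$-th
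obstacle has $k_i$ concave corners. Put $p=\sum k_i$. By
\cite[Theorem 3]{Fou}, if $n\ge2$, the diffusion rate of almost every such table
in almost every direction is the top Lyapunov exponent $\lambda_1^+$ of the
Hodge bundle over the stratum $\quadra(1^{4n+p},-1^p)$, of genus $g=n+1$.

This leaves the value of the rate open. The experiments of \cite{Fou}, for $p=0$
and $p=10$, indicate that it tends to $1/2$ as $n\to\infty$. This is the
quadratic counterpart of the conjecture of Kontsevich and Zorich \cite{KZ} on the
second exponent of non-hyperelliptic Abelian strata. The hyperelliptic case,
where the limit is $1$, was settled in \cite{EKMZ}. For our strata, later work
concerns the sum of the exponents, through the formula of \cite{EKZ}. The sum
has order $p^{-1/2}$ when $g$ is fixed \cite[Corollary 1.7]{CMS}, and equals
$5g/18+O(1)$ when $p$ is fixed \cite[Corollary 1.9]{Agg}. With \cite{For} this
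gives $5/18-o(1)\le\lambda_1^+<1$, and we know of no better bounds in large
genus. (For recent progress on the orbit closures of polygons with holes, see
\cite{Ayg}.) We prove the following.

\begin{theorem*}
For every $p\ge0$ there is a constant $C_p$ such that, for all $g\ge3$,
$$\Bigl|\lambda_1^+\bigl(\quadra(1^{4g-4+p},-1^p)\bigr)-\frac12\Bigr|
\le\frac{C_p}{(\log g)^{1/5}}.$$
\end{theorem*}

Combining this with Fougeron's theorem gives the statement for billiards.

\begin{theorem*}
Let $n\ge2$ and $p=\sum k_i$. For almost every table in
$\mathcal B_n(k_1,\dots,k_n)$ and almost every direction, the diffusion rate is
within $C_p(\log n)^{-1/5}$ of $1/2$. In particular, the generic diffusion rate
among $n$ rectangles per period tends to $1/2$.
\end{theorem*}

The proof has two ingredients. The first is a description of a Masur--Veech
random surface of large genus (Section \ref{sec:random}). Its zeros are evenly
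spread, its short loops are far apart, and it is an expander. We derive this
from the volume formulas of \cite{Agg} and \cite{CMS}, by a count which is
postponed to the appendix. The use of volumes to bound a Cheeger constant follows
Mirzakhani \cite{Mir}, and the exclusion of nearby loops is the tangle-free
condition of \cite{Fri} and \cite{MT}. The local geometry of random Abelian
differentials is studied in \cite{MRR} and \cite{BRV}.

The second ingredient is a family of independent local deformations of the
surface which keep the top Oseledets direction fixed (Section \ref{sec:walk}).
They turn a horizontal leaf into a Markov chain until it returns to a place it
has already visited. The exponent $1/2$ then comes from Gordin's martingale
approximation \cite{Gor} (Section \ref{sec:growth}). Section \ref{sec:remarks}
says what is left open.

\section{Half-translation surfaces}

We fix $p$, take $g$ large and put $\chi_0=2g-2+p$. The letter $C$ denotes
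constants which depend only on $p$ and may change from line to line.

\subsection{Volumes}

In $\quadra_{g,p}=\quadra(1^{4g-4+p},-1^p)$ we label the poles but not the
zeros. Let $\nu$ be Lebesgue measure in period coordinates, normalised by the
lattice of surfaces tiled by unit squares with all singularities at vertices.
Put
$$Z_{g,p}=\int e^{-\area}\,d\nu,\qquad \Prob=e^{-\area}\,\nu/Z_{g,p}.$$
Rescaling to area one sends $\Prob$ to the Masur--Veech probability measure.

Up to a power of $2$ with exponent affine in $(g,q)$, the number $Z_{g,q}$ is
$$Z'_{g,q}=\frac{(6g-7+2q)!}{(4g-4+q)!}\Vol\quadra_{g,q},$$
where $\Vol$ is the usual volume with all singularities labelled. We use the
following results.
\begin{itemize}
\item For fixed $q$, $\Vol\quadra_{g,q}\sim\frac4\pi2^q(8/3)^{4g-4+q}$
\cite[Theorem 1.7]{Agg}.
\item For $g\ge2$, $Z'_{g,q}=\pi^{2q}\sum_{i=0}^gc_{g,i}\,(4g-7+2q+i)!!$
\cite[Theorem 1.3]{CMS}. The $c_{g,i}$ are positive multiples of integrals
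$\int\psi_1^2\cdots\psi_k^2\lambda_{g-i}$, which are nonnegative by nefness.
\item $Z'_{1,q}=\frac13\pi^{2q}((2q-3)!!+(2q-2)!!)$ \cite[Corollary 1.5]{CMS},
and $\Vol\quadra_{0,q}=2\pi^2(\pi^2/2)^{q-4}$ \cite{AEZ}.
\end{itemize}
They give $Z_{g,q+1}\le C(g+q)Z_{g,q}$. By Stirling's formula there are
constants $c_0,c_1$ such that, for all $g',q$ and with $\chi=2g'-2+q$,
\begin{equation}\label{eq:Z}
Z_{g',q}\le C^{q+1}c_0^{\chi}\chi^{c_1}\chi!,\qquad
Z_{g,p}\ge C^{-1}c_0^{\chi_0}\chi_0^{c_1}\chi_0!.
\end{equation}

\subsection{Universal cover}

We discard the null set of surfaces with a horizontal or vertical saddle
connection. Let $\tilde X$ be the universal cover of $X$, regarded as an orbifold
with points of order two at the poles. It is a CAT(0) plane whose only
singularities are the lifts of the zeros. The deck group is Fuchsian. So each
nontrivial element lies in a unique maximal cyclic subgroup, which is infinite
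or of order two.

Collapsing the vertical leaves of $\tilde X$ gives an $\R$-tree $\tree$, in which
horizontal segments embed isometrically. Collapsing the horizontal leaves gives
a second tree. An element $\gamma$ of infinite order has translation lengths
$x(\gamma),y(\gamma)>0$ in these trees. They are the horizontal and vertical
variations of its closed geodesic. An involution fixes one point of $\tree$,
which we call its axis.

A \emph{rectangle} is a Euclidean rectangle in $\tilde X$ with horizontal and
vertical sides, so it has no zero in its interior. By Gauss--Bonnet, two
horizontal segments with the same image in $\tree$ are opposite sides of a
rectangle.

\subsection{Stars and bands}

We use a variant of zippered rectangles \cite{Vee,BL}. A \emph{star} at a
singularity is a union of initial segments, its \emph{legs}, one on each vertical
separatrix. Their free ends are the \emph{tips}. A \emph{section} is a nonempty
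union of stars at distinct singularities.

Cut $X$ along a section. Cut also along the horizontal rays issued from the tips
and from the remaining singularities, until they meet the section. The pieces are
Euclidean rectangles, called \emph{bands}. A band $e$ has a horizontal
\emph{length} $\ell_e$ and a vertical \emph{width} $w_e$.

The bands are the edges of a ribbon graph $G$. It has a trivalent vertex for each
tip and each remaining zero, a univalent vertex for each remaining pole, and a
face for each star. A corner $c$ of $G$ carries the length $a_c$ of the
corresponding ray. At either end of $e$ we have $\ell_e=a_c+a_{c'}$, where $c,c'$
are the adjacent corners. So the $a_c$ are linear functions of $\ell$, and
$\ell$ lies in the cone
$$\mathcal C(G)=\{\ell: a_c\ge0\text{ for all }c\}$$
defined by the triangle inequalities. At a tip, the corner containing the leg is
\emph{null}, meaning that $a_c=0$.

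On $\mathcal C(G)$ and on its faces, $d\ell$ denotes Lebesgue measure normalised
by the lattice where all $a_c$ are integers. On the full cone it is
$2^{1-V}\prod d\ell_e$, where $V$ is the number of vertices.

\begin{lemma}\label{lem:coord}
Up to null sets, surfaces with a section of $F$ stars correspond bijectively to
the data $(G,\text{null corners},w,\ell)$ in which each of the $F$ faces has one
or three null corners, and three null corners cut their face into arcs whose
widths satisfy the triangle inequalities. The area is $w\cdot\ell$. If $R$ is the
vector of leg lengths, then $d\nu\,dR=2^{1-F}dw\,d\ell$.
\end{lemma}

\begin{proof}
To recover the surface, zip each face from its null corners. The leg lengths are
determined, since the arcs have widths $R_i+R_j$, or $2R$ at a pole. The
correspondence is locally linear. The surface is square-tiled with integer legs
exactly when all $a_c,w_e$ are integers and all faces have even perimeter. The
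parity conditions have index $2^{F-1}$.
\end{proof}

The next formula is close to the ribbon graph expressions for volumes in
\cite{DGZZ,BCDGW}.

\begin{lemma}\label{lem:mass}
Let $G$ range over connected ribbon graphs of genus $g'$, with $F$ labelled faces
of perimeters $b_i(w)$, $q$ labelled univalent vertices, and all other vertices
trivalent. For every $\varphi\ge0$,
$$\sum_G\frac1{|\operatorname{Aut}G|}\int\!\!\int_{\mathcal C(G)}
\varphi(b(w))\,e^{-w\cdot\ell}\,d\ell\,dw
\le C^FZ_{g',F+q}\int\varphi(b)\prod_i\frac{db_i}{b_i}.$$
Here $Z_{0,3}$ and $Z_{1,1}$ are read as $1$. Such a graph has $2(2g'-2+F+q)$
vertices.
\end{lemma}

\begin{proof}
Let $\psi_i\in\mathcal C(G)$ have corners $1$ on the $i$-th face and $0$
elsewhere, so that $w\cdot\psi_i=b_i$. If $G$ has more than two vertices, almost
every $\ell$ is uniquely of the form $\ell^0+\sum t_i\psi_i$, where $t_i>0$ and
$\ell^0$ has one null corner in each face. Integrating over $t_i$ gives $1/b_i$.
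Now apply Lemma \ref{lem:coord} to $(G,w,\ell^0)$, with stars at $F$ poles. The
finitely many graphs with two vertices are checked by direct integration.
\end{proof}

A \emph{diagram} is a section of $F$ stars centred at zeros, together with $k$ of
its bands. We view it as an embedded graph whose vertices are the stars. The
\emph{complexity} of a complementary component is minus its Euler characteristic
after removing the poles. The complexities add up to $\chi_0+F-k$.

Only a disc without poles has negative complexity. Such a disc has at least three
sides, because the part of $G$ inside it is a trivalent tree. The \emph{group} of
a connected diagram is the image of its fundamental group in the deck group. If
$k=F$, the group is nontrivial exactly when there is no such disc. If $k=F+1$, it
is noncyclic exactly when there is no such disc.

\section{Lyapunov exponents}

Write $X_t=\operatorname{diag}(e^{-t},e^t)X$. For $v\in H^1(X;\R)$ put
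$$\|v\|_{1,X}=\inf_{[\omega]=v}\int_X|\omega|,\qquad
\|v\|_{\infty,X}=\sup_\gamma\frac{|v(\gamma)|}{\operatorname{length}(\gamma)}.$$
The logarithms of both norms are $1$-Lipschitz along the flow, and either norm
computes the Lyapunov exponents.

The spectrum of $H^1(X;\R)$ over $\quadra_{g,p}$ is simple
(\cite[Corollary 1.2]{Gut}, \cite[Theorem 10.1]{BDGGS}). From now on $v$ spans the
top Oseledets line of $X$, which consists of the vectors that decay fastest as
$t\to-\infty$.

This line does not change when we vary only the imaginary parts of the periods.
Indeed, two nearby surfaces of this kind are related by a piecewise affine map
$(x,y)\mapsto(x,y')$, and this map stays uniformly bi-Lipschitz as $t\to-\infty$.
In particular, \emph{the line is constant when $w$ varies and $G$, its null
corners and $\ell$ are fixed.}

We use the scales
$$\Lambda=\log g,\quad K=e^{(\log\Lambda)^3},\quad
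t_1=\lceil\Lambda^{0.22}\rceil,\quad t_2=\lceil\Lambda^{0.48}\rceil,\quad
T=e^{t_2}.$$
We write $A\lesssim B$ for $A\le K^CB$. Thus $\Lambda\lesssim1$, while every fixed
power of $K$ is $e^{o(t_1)}$. \emph{With high probability} means with probability
$1-O(1/\Lambda)$.

\begin{proposition}\label{prop:step}
With high probability both of the following hold.
\begin{enumerate}[label=(\roman*)]
\item $\|v\|_{\infty,X_{t_2}}\lesssim e^{t_2/2}\|v\|_{\infty,X}$.
\item For $t=t_1$ or for $t=t_2$, we have
$\max_{j=0,\dots,t}\|v\|_{1,X_j}\gtrsim e^{t/2}\|v\|_{1,X}$.
\end{enumerate}
\end{proposition}

The rest of the article proves this proposition. We first deduce the theorem.

\begin{proof}[Proof of the first theorem]
By the ergodic theorem, $\lambda_1^+t_2$ is the expectation of
$\log(\|v\|_{\infty,X_{t_2}}/\|v\|_{\infty,X})$. This variable is at most $t_2$,
so (i) gives
$$\lambda_1^+\le\tfrac12+C(\log K)/t_2+C/\Lambda.$$

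Now follow a generic orbit through integer times. If (ii) holds at the current
time, advance by the $j$ it provides. Then $j\ge1$, and $\log\|v\|_1$ gains at
least $j(\frac12-C(\log K)/t_1)$. Otherwise advance by $1$, losing at most $1$.
The times at which (ii) fails have density $O(1/\Lambda)$. Hence
$$\lambda_1^+\ge\tfrac12-C(\log K)/t_1-C/\Lambda.$$
Finally $(\log K)/t_1=O(\Lambda^{-1/5})$.
\end{proof}

\section{Random surfaces of large genus}\label{sec:random}

\subsection{Generic geometry}

The following count is proved in the appendix.

\begin{proposition}\label{prop:count}
Let $n=F+k\le\chi_0/100$, let $s>0$, and let $m$ be an integer with
$-1\le m\le\chi_0/4$. Consider the diagrams with $F$ stars and $k$ bands of length
at most $s$, all of whose complementary components have complexity at most
$\chi_0-m$. Let $\mathcal N(X)$ be their number, integrated over leg lengths in
$[1/2,4]$. Then
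$$\E\,\mathcal N\le\Theta\Bigl(\frac{\max(m,1)}{\chi_0}\Bigr)^m,\qquad
\Theta=\exp\bigl(Cn\log^2(n+s+|m|+2)\bigr).$$
If $s\le1$, $k\ge1$ and only connected diagrams are counted, the bound may be
multiplied by $s^{\max(F-1,1)}$.
\end{proposition}

\begin{proposition}\label{prop:geom}
With probability at least $1-K^{-1/3}$, all the surfaces $X_j$ with $j\in\Z$ and
$|j|\le5t_2$, and their quarter turns, have the following properties.
\begin{enumerate}[label=(\alph*)]
\item In the cover, a ball of radius $10/K$ contains at most $\Lambda$ zeros. A
horizontal segment of length $1/K$ meets at most $\Lambda$ stars with unit legs.
An element of infinite order moves every point by at least $1/K$.
\item A connected diagram with at most four stars, legs at most $3$ and bands of
length at most $T^2$ has cyclic group.
\item A horizontal segment of length $T^2$ meets at most $K^4$ lifts of any one
star with legs at most $2$.
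\item No rectangle has length $K^{10}$ and height $1/4$.
\item $\inf_c\int|f-c|\lesssim\int|df|$ for every function $f$ of bounded
variation.
\end{enumerate}
\end{proposition}

Here and below all stars are centred at zeros. We call such an $X$
\emph{regular}. Applying (a) and (d) at a suitable time gives, for a regular $X$,
\begin{gather}
x(\gamma)y(\gamma)\ge K^{-3}\quad\text{if }0<x(\gamma),y(\gamma)\le T^3,
\label{eq:sys}\\
\text{a rectangle with sides at most $T^3$ has area}\lesssim1.\label{eq:rect}
\end{gather}
Before the proof we record a consequence of (a) alone.

\begin{lemma}\label{lem:bounded}
Assume (a) for all the surfaces in Proposition \ref{prop:geom}. Let
$E\subset\tilde X$ be a horizontal or vertical segment of length $\lesssim1$, or a
ball of radius $1/K$ for the metric of some $X_j$ with $e^{|j|}\lesssim1$.

The points reached from $E$ by at most three horizontal or vertical segments of
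length $\lesssim1$ are covered by $\lesssim1$ rectangles with sides $\lesssim1$.
In particular they include $\lesssim1$ zeros. If a section has legs at most $2$ and
bands of length $\lesssim1$, then $E$ meets $\lesssim1$ of its stars and bands.
\end{lemma}

\begin{proof}
A ball of radius $1/K$ lies in the set of points within $1/K$ of its centre in
both trees. This set has at most $\Lambda$ zeros, and their vertical separatrices
cut it into $O(\Lambda)$ rectangles.

By (a) at a suitable time, a vertical segment of length $\lesssim1$ meets
$\lesssim1$ horizontal separatrices of length $\lesssim1$. So flowing a rectangle
horizontally for time $\lesssim1$ sweeps out $\lesssim1$ rectangles. The same holds
vertically, and we iterate. The last assertion follows because each star comes
from a zero, and each horizontal side of a band comes from a singularity or a tip.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:geom}]
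By invariance of $\Prob$, it suffices to prove each property for $X$ with failure
probability $O(\Lambda K^{-1/2})$.

(a) Link two zeros of $\tilde X$ if a horizontal segment of length $s=20/K$ meets
both their stars with unit legs. Suppose that a connected component has more than
$\Lambda$ elements, or contains two lifts of one zero. Then some $F\le\Lambda$
zeros of $X$ carry, for all legs in $[1,2]$, a connected diagram with bands of
length at most $s$ of one of two kinds: a tree with $F=\lfloor\Lambda\rfloor$, or
a diagram with $k=F$ and nontrivial group.

Apply Proposition \ref{prop:count} with $m=-1$ and $m=0$ respectively. Since
$\Theta=K^{o(F)}$, the total probability is at most $K^{-1/2}$. The cutting used in
Lemma \ref{lem:bounded} shows that all zeros in a ball of radius $10/K$ lie in one
component. An element of infinite order attains its least displacement at a zero.
This proves (a).

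(b) A counterexample persists when the legs grow. It then contains a connected
diagram with $k=F+1$ and noncyclic group, for all legs in $[3,4]$. With $m=1$,
Proposition \ref{prop:count} bounds the probability by $e^{Ct_2^2}/g$.

For (c) and (d) we need one more estimate. Consider sections with at most two
stars and legs in $[1,3]$. Multiplying the width of one band by $15/16$ keeps the
legs in $[1/2,4]$. If that band has area at least $K$, it multiplies the density
$e^{-w\cdot\ell}$ by at least $e^{K/16}$. So by Lemma \ref{lem:coord} the expected
number of bands of area at least $K$, integrated over the legs, is at most
$Cg^3e^{-K/16}$. It is therefore enough to produce such a band, for all legs in a
unit cube, whenever (c) or (d) fails.

(c) Take legs in $[2,3]$. By (b) the star has at most one band $e$ of length at
most $T^2$. A segment meeting $M$ lifts crosses $e$ at least $M-1$ times in a row.
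No side of a band is glued to itself, so all the crossings have the same
direction. Hence the two sides of $e$ are glued to each other with some offset
$y$, and $w_e\ge(M-3)y$. The band then contains a closed geodesic with variations
$\ell_e$ and $y$. By \eqref{eq:sys} its area is at least $(M-3)K^{-3}$. This is
at least $K/2$ when $M>K^4$, and the estimate above applies equally to $K/2$.

(d) Extend a counterexample horizontally until both vertical sides contain a
zero. The stars at these zeros, with any legs in $[1,2]$, cover both sides. Keep
the leftmost part of length $K^{10}$. A lifted star that meets it meets one of its
horizontal sides, so by (c) there are at most $4K^4$ of them.

Choose a horizontal strip of height $K^{-4}/C$ in this part containing no tip,
and the longest gap between stars in the strip. We obtain a vertical segment of
the section, of height $K^{-4}/C$, whose leaves travel at least $K^6/C$ before
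returning to the section. They return before meeting a zero. So the tips and poles
divide them among at most $13+p$ bands, one of which has area at least $K$.

(e) Put a star at every zero, with independent uniform legs in $[1,2]$. By (d)
the bands have length at most $K^{10}$. The stars and bands cut $X$ into triangles
and $p$ monogons.

Suppose that only $k$ bands join a set of zeros $\mathcal S$ to its complement,
and that both sets have at least $\Lambda^3k$ elements. The sides of the triangles
adjacent to these bands form a diagram with $n\le4k$. Each complementary component
contains zeros from only one of the two sets. By Gauss--Bonnet its complexity is
at most half its number of zeros plus $Ck$, hence at most $\chi_0-m$ with
$m=\lfloor\Lambda^3k/10\rfloor$. Proposition \ref{prop:count} bounds the probability
of this by $\sum_ke^{Ck\Lambda^2}4^{-m}$. So we may choose the legs such that
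\begin{equation}\label{eq:exp}
\min(|\mathcal S|,|\mathcal S^c|)\le\Lambda^3k\quad\text{for every }\mathcal S.
\end{equation}

By the coarea formula it is enough to prove (e) for the indicator of a region $U$
with smooth boundary of length $\lambda$. By (a), a boundary component shorter than
$1/K$ bounds a disc with at most one pole. By the CAT(0) isoperimetric inequality,
the area of this disc is less than the length of its boundary. Adding or removing
these discs changes $\area(U)$ by at most $\lambda$.

The remaining boundary meets $\lesssim\lambda$ stars and bands, by Lemma
\ref{lem:bounded}. Let $\mathcal S$ be the set of zeros in $U$. Then
$k\lesssim\lambda$ and $\area(U)\lesssim|\mathcal S|+\lambda$, and likewise for the
complement. Now apply \eqref{eq:exp}.
\end{proof}

\subsection{Two useful lemmas}

Let $X$ be regular and put $r=K^{-2}$. A \emph{box at time $j$} is a rectangle
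which is a square of side $r$ in $\tilde X_j$. The first lemma lets us travel
through boxes.

\begin{lemma}\label{lem:thick}
For $|j|\le5t_2$ there is a deck-invariant set $\mathcal O\subset\tilde X_j$ of
centres of boxes with the following properties. Every horizontal segment of length
$3\Lambda r$ meets $\mathcal O$. Every path with ends in $\mathcal O$ can be
replaced by a path in $\mathcal O$ lying within $2\Lambda r$ of it.
\end{lemma}

\begin{proof}
By (a), each component of the open $r$-neighbourhood of the zeros has diameter at
most $2\Lambda r$. Fill in its holes, which does not increase the diameter. Let
$\mathcal O$ be the complement of the filled components. A path is rerouted along
the boundaries of the maximal ones.
\end{proof}

Now fix a star with legs at most $2$ at every zero. Let $\sigma\subset\tilde X$ be
a horizontal segment of length at most $T^2$. A \emph{loop at $z\in\sigma$} is a
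diagram which is a cycle of one or two bands, each of length at most $T^2$,
passing through a star that contains $z$. Its length is the total length of its
bands.

\begin{lemma}\label{lem:loops}
There are $a\ge0$ and an interval $I\subset\sigma$, with $|I|\lesssim a$, such that
every loop at a point $z\in\sigma$ has length at least $a+2d(z,I)$.
\end{lemma}

\begin{proof}
Each loop defines a nontrivial deck transformation. Two loops and the part of
$\sigma$ between them lie in a diagram as in (b). So all these transformations are
powers of one element $\gamma$. Let $a$ be its translation length in $\tree$, and
let $I$ be the projection of its axis to $\sigma$. A loop at $z$ has length at
least the displacement of $z$ in $\tree$, which is at least $a+2d(z,I)$.

If $\gamma$ is an involution, then $I$ is a point. Otherwise suppose that $|I|>a$.
Then $\sigma$ and $\gamma\sigma$ bound a rectangle of length $|I|-a$. Its height is
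at least $y(\gamma)$. It is at most $C$, because a power of $\gamma$ moves the leaf
of $\sigma$ by at most $C$. Now \eqref{eq:rect} and \eqref{eq:sys} give
$|I|-a\lesssim1/y(\gamma)\lesssim a$.
\end{proof}

\section{Random walks}\label{sec:walk}

\subsection{Scatterers}

Put $\eta_0=K^{-12}$. A horizontal segment crosses a leg \emph{well} if it does so
at a distance from the centre between $\eta_0$ and $1/4$.

Let $X$ be regular. By (d), a segment of length $3\Lambda K^{10}$ sees more than
$2\Lambda$ zeros within vertical distance $1/4$ on each side. By (a) at a suitable
time, at most $\Lambda$ of them are within $\eta_0$. So we can fix $L_1\lesssim1$
with two properties. Every horizontal segment of length $L_1$ crosses well a leg
centred above it and a leg centred below it. No rectangle has length $L_1$ and
height $\eta_0/2$.

Parameters $L_0,L\lesssim1$ and $\rho\gtrsim1$ are chosen in Lemma \ref{lem:good},
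and we put $\eta=\eta_0/(100L_0)$. Given $X$, mark each zero independently with
probability $\rho$. Put stars at the marked zeros, with independent uniform legs in
$[1,2]$.

A \emph{pair} is a component with exactly two stars of the graph formed by the
bands of length at most $L_0$. In each pair choose uniformly an oriented band of
length at most $L_0$ joining its two stars. We call this band the \emph{spacer},
and write $A$ and $B$ for its first and second star. A \emph{scatterer} is a pair
with its spacer, or a star belonging to no pair.

The \emph{frozen data} consist of $G$ with its null corners, the lengths $\ell$, the
choice of the spacers, the widths of all other bands, and the integers
$\lfloor w_e/2\eta\rfloor$ for the spacers. What remains is the \emph{environment}
$(\xi_i)$, where $\xi_i\in[-\eta,\eta]$ is the width of the $i$-th spacer minus the
midpoint of its interval.

By Lemma \ref{lem:coord}, $w$ has conditional density proportional to
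$e^{-w\cdot\ell}$ on the set where all legs lie in $[1,2]$. Each leg depends on at
most one $\xi_i$. So, \emph{given the frozen data, the $\xi_i$ are independent, and
we may take $v$ constant.}

A pair is \emph{active} if all values $\xi_i\in[-\eta,\eta]$ are possible, and the
following holds for each of them. The two sides of the spacer lie inside two legs
pointing in opposite directions, and the side on $A$ is at distance at least $1/2$
from the centre. That leg of $A$ is then called \emph{active}. For an active pair
the density of $\xi_i$ lies between $1/(C\eta)$ and $C/\eta$.

An environment is \emph{good} if $X$ is regular and every horizontal segment of
length $L$ crosses an active leg well.

\begin{lemma}\label{lem:good}
The parameters can be chosen so that the environment is good with probability at
least $1-2K^{-1/3}$.
\end{lemma}

\begin{proof}
Fix a regular $X$, and consider first the stars with legs $2$ at all zeros. Call a
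zero $z$ a \emph{candidate} if its star, taken alone, has no band of length at most
$L_0$.

Given a leg of a candidate, start a generic horizontal ray from it at distance
about $3/4$ from $z$. If the ray meets at distance $x$ a star which it has met
before, Lemma \ref{lem:loops} gives $a+2d(x,I)\le x$. All such $x$ lie in a single
range $[y,K^Cy]$. We choose $L_0\lesssim1$ so large that this range must miss
$[L_1,2L_1]$ or $[L_0/2,L_0]$.

In that window the ray crosses well a star which it has not met before, centred at
a zero $z'$ on the side towards which our leg points. The band between the two
stars has length in $[L_1,L_0]$, hence width less than $\eta_0/2$.

Call two zeros neighbours if a horizontal segment of length $L_0$ meets both their
stars. By Lemma \ref{lem:bounded} a zero has at most $D\lesssim1$ neighbours. Take
$\rho=1/(2D)$. Our leg is active as soon as the following happen:
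\begin{itemize}
\item $z$ and $z'$ are marked, with legs in $[1.1,1.9]$;
\item none of their other neighbours is marked;
\item the band above is chosen as the spacer, oriented from $z$ to $z'$.
\end{itemize}
By (b) there are boundedly many possible spacers, so this has probability
$\gtrsim1$.

Consider $M\lesssim1$ consecutive legs crossed well by a leaf. By Lemmas
\ref{lem:loops} and \ref{lem:bounded}, all but $K^C$ of them belong to candidates,
with $C$ independent of $M$. By (c) and the bound $D$, we can select $M/K^C$ of
them for which the events above involve disjoint sets of zeros. So for a suitable
$M\lesssim1$, the probability that none of the $M$ legs is active is at most
$g^{-2}$.

As for an interval exchange, only $O(gM)$ such lists of legs occur. A union bound
proves the lemma with $L=\max(ML_1,L_0)$.
\end{proof}

With high probability, then, the frozen data give good environments conditional
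probability at least $1-1/\Lambda$. \emph{We fix such frozen data.} Until the
appendix, $\E$ and $\Prob$ refer to the environment unless we say otherwise.

\subsection{The Markov chain}

Let $\Omega$ be the disjoint union of the vertical sides of the bands other than
the spacers, with Lebesgue measure. Let $\Omega_i$ be the part lying on the $i$-th
scatterer. Its measure is between $2$ and $24$.

Crossing a band defines an involution $\alpha$ of $\Omega$. Crossing a scatterer
defines an involution $\iota$, whose restriction to $\Omega_i$ depends only on
$\xi_i$. Both preserve the measure, and $\tau=\iota\alpha$ is the return map of the
horizontal foliation.

Let $(x_k)$ be the Markov chain with operator $Pf=\E\,f\circ\tau$, started from
Lebesgue measure. A sequence $x_0,\dots,x_k$ is \emph{fresh} if $x_1,\dots,x_k$ lie
on distinct scatterers. By independence, \emph{the law of
$(x,\tau x,\dots,\tau^kx)$ and the law of the chain agree on fresh sequences.}

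\begin{lemma}\label{lem:fresh}
In a good environment, every orbit segment with at most $T^{3/2}$ steps is a
concatenation of $\lesssim1$ fresh ones.
\end{lemma}

\begin{proof}
Cut the segment greedily. Each cut comes from a piece of leaf which leaves a
scatterer at a point $z$ and next returns to it after some length $\lambda$. These
pieces are disjoint. Adding the spacer if necessary, each gives a loop at $z$, so
$\lambda+L_0\ge a+2d(z,I)$ by Lemma \ref{lem:loops}.

The pieces with $\lambda\le L_0$ start in an interval of length $\lesssim1$, which
meets $\lesssim1$ stars. The others satisfy $\lambda\ge a/2+d(z,I)$. Since
$|I|\lesssim a$ and $\log T\lesssim1$, there are $\lesssim1$ of these as well.
\end{proof}

We need coordinates on an active pair. The legs of $A$ bound three sectors, and the
spacer leaves through sector $1$. Write $(j,y)$ for a point on the boundary of
sector $j$ near the centre. Choose the coordinates so that, when $\xi_i=0$, the point
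$(j,y)$ is glued to $(j+1,-y)$ for $y>0$, and the active leg lies between sectors
$1$ and $2$. For $\xi_i=\xi$, zipping from the tips gives
\begin{equation}\label{eq:glue}
\begin{aligned}
(1,y)&\sim(2,\xi-y)\ \text{ and }\ (2,y)\sim(3,-y)&&\text{for }y>\xi/2,\\
(1,y)&\sim(3,-y)&&\text{for }y<\xi/2.
\end{aligned}
\end{equation}
The \emph{zone} of the pair is
$$I_i=\{1\}\times[10\eta,0.3]\ \cup\ \{2\}\times[-0.3,-10\eta].$$
For the other scatterers we put $I_i=\emptyset$.

\begin{lemma}\label{lem:zone}
Let $q\in\{1,2\}$. For any functions $f,f^*$ on $\Omega_i$ there is a constant $c_i$
such that
$$\int_{I_i}|f-c_i|^q\lesssim\E\int_{\Omega_i}|f\circ\iota-f^*|^q.$$
\end{lemma}

\begin{proof}
Write $\approx$ for equality in $L^q$ up to an error of the allowed size. By
\eqref{eq:glue}, $f(1,y)\approx f^*(2,-y')$ on the set of $y,y'\in[0,0.4]$ with
$|y-y'|<\eta$. Chaining $O(1/\eta)$ intervals gives $f(1,y)\approx c$ on $[0,0.4]$.
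In the same way $f^*(1,y)\approx f(2,-y)\approx c'$ there.

Now take $y\in[0,\eta/4]$. The point $(3,-y)$ is glued to $(1,y)$ when $\xi>\eta/2$,
and to $(2,y)$ when $\xi<0$. Hence $f(2,y)\approx f(1,y)\approx c$. When
$\xi>\eta/2$, the point $(2,y)$ is glued to $(1,\xi-y)$, so $f(2,y)\approx c'$. Thus
$c\approx c'$.
\end{proof}

\subsection{Cohomology}

Let $\mathcal G$ be the graph whose vertices are the scatterers and whose edges are
the bands other than the spacers. It is part of the frozen data, so we may study it
in any good environment. Its degrees are $\lesssim1$ by Lemma \ref{lem:bounded}.

Let $\mathcal S$ be a set of vertices with $k$ boundary edges. The union $U$ of these
scatterers and the adjacent half-bands has perimeter $\lesssim k$. The unit
horizontal segments issued from $\mathcal S$ cover each point $\lesssim1$ times, and
those which leave $U$ have measure $\lesssim k$. So
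$|\mathcal S|\lesssim\area(U)+k$, and (e) gives
$\min(|\mathcal S|,|\mathcal S^c|)\lesssim k$.

By Cheeger's inequality the lazy random walk on $\mathcal G$ mixes in $\lesssim1$
steps. Hence $\mathcal G$ has diameter $\lesssim1$, and its inverse Laplacian has
norm $\lesssim1$ on functions of mean zero, both in $\ell^1$ and in $\ell^\infty$.

Choose a function $\Phi$ on the lifted scatterers with
$\Phi(\gamma S)=\Phi(S)+v(\gamma)$. Its increments $u_e$ form a cochain on
$\mathcal G$. We choose $\Phi$ harmonic, and write $\|u\|_1=\sum|u_e|$ and
$\|u\|_\infty=\max|u_e|$. The projection onto harmonic cochains has norm $\lesssim1$
for both norms. Therefore
\begin{equation}\label{eq:harm}
\|u\|_1\lesssim\min_c\|u-dc\|_1,\qquad
\|u\|_\infty\lesssim|v(\gamma_0)|\lesssim\|v\|_{\infty,X},
\end{equation}
where $\gamma_0$ is a cycle of $\mathcal G$ with $\lesssim1$ edges, determined by the
frozen data. To find $\gamma_0$, compare $u$ with the representative that vanishes on
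a breadth-first spanning tree.

Extend $\Phi$ to $\tilde X$ by making it constant on each scatterer and the adjacent
half-bands. Its total variation on $X$ is $\lesssim\|u\|_1$, so
\begin{equation}\label{eq:L1}
\|v\|_{1,X}\lesssim\|u\|_1.
\end{equation}

We view $u$ as a function on $\Omega$, with $u\circ\alpha=-u$. For a function $f$ on
$\Omega$ put $f^*=(f+u)\circ\alpha$, so that
$$(f\circ\iota-f^*)\circ\alpha=f\circ\tau-f-u.$$

Let $j_0=\lceil\log(L/r\eta)\rceil$. For an edge $e$ of $\mathcal G$, let $U(e)$ be
the set of scatterers within distance $1/K$, in $X_{j_0}$, of the union of $e$ and its
two scatterers. In a good environment, Lemma \ref{lem:bounded} shows that
$|U(e)|\lesssim1$, and that each scatterer lies in $\lesssim1$ of these sets.

\begin{lemma}\label{lem:detect}
Fix a good environment, $q\in\{1,2\}$, a function $f$ and constants $c_k$. Let
$\bar f_i$ be the mean of $f$ on $\Omega_i$. For each edge $e$ from $i$ to $i'$,
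\begin{multline*}
|u_e+\bar f_i-\bar f_{i'}|^q+\int_{\Omega_i}|f-\bar f_i|^q\\
\lesssim\sum_{k\in U(e)}\Bigl(\int_{\Omega_k}|f\circ\iota-f^*|^q
+\int_{I_k}|f-c_k|^q\Bigr).
\end{multline*}
The same holds with $u$ and $\Phi$ replaced by $0$.
\end{lemma}

This lemma carries information from the zones to the whole surface.

\begin{proof}
Write $\approx$ for equality in $L^q$, for the transverse measure, up to the allowed
error. Define $\tilde f$ on the oriented horizontal leaves of $\tilde X$ as follows.
After a leaf leaves a scatterer $S$ at $x$, the value is $f(x)-\Phi(S)$ until it
leaves the next one. The jumps of $\tilde f$ are the values of $f\circ\iota-f^*$.

Let $E$ be a lift of the union of $e$ and its two scatterers. Measure distances at
time $j_0$, and consider the boxes centred on an $r/10$-net of the part of
$\mathcal O$ within $10\Lambda r$ of $E$. By Lemma \ref{lem:bounded} there are
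$\lesssim1$ of them. A horizontal segment of length $4\Lambda r$ crosses $\lesssim1$
scatterers, so $\tilde f$ is $\approx$ constant along such segments near these boxes.

At time $0$, a box $Q$ has length at least $L$ and height at most $\eta$. Its midline
crosses an active leg well, on a scatterer $S_k$. So all its leaves cross the zone
$I_k$. Hence $\tilde f\approx c_k-\Phi(S_k)$ on $Q$, for both orientations.

Neighbouring boxes share leaves of measure $\gtrsim1$, so their constants are
$\approx$ equal. Since $E$ is connected, Lemma \ref{lem:thick} shows that all the
boxes within $4\Lambda r$ of $E$ have $\approx$ the same constant. Every leaf issued
from $E$ meets one of them within distance $3\Lambda r$. So $f-\Phi$ is $\approx$ one
and the same constant on both scatterers of $E$.
\end{proof}

\subsection{Martingale approximation}

Apply Lemmas \ref{lem:zone} and \ref{lem:detect} with $u=0$ and $q=2$, in a good
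environment where $\int|f\circ\tau-f|^2$ is at most twice its mean. Sum over the
edges and use the spectral gap of $\mathcal G$. For $f$ of mean zero we get
$$\|f\|_{L^2}^2\lesssim\E\int|f\circ\tau-f|^2=2\langle f,f-Pf\rangle.$$
So $P'=(1+P)/2$ contracts these functions by a factor $1-K^{-C}$.

The function $u$ has mean zero. For a suitable $k_0\lesssim1$ put
$h=\frac12\sum_{k<k_0}P'^ku$ and $u'=P'^{k_0}u$. Then $u=h-Ph+u'$, and
$$\|h\|_\infty\lesssim\|u\|_\infty,\qquad\|h\|_{L^1}\lesssim\|u\|_1,\qquad
\|u'\|_{L^2}\le g^{-10}\|u\|_\infty.$$
With $d_j=h(x_{j+1})-Ph(x_j)$ and $M_k=\sum_{j<k}d_j$ we have
\begin{equation}\label{eq:mart}
\sum_{j<k}u(x_j)=M_k+h(x_0)-h(x_k)+\sum_{j<k}u'(x_j),
\end{equation}
and $M_k$ is a martingale for the chain.

Finally apply the same two lemmas with $q=1$ and $f=-h$. In this case
$f\circ\tau-f-u=-d_0-u'$. With \eqref{eq:harm} we obtain
\begin{equation}\label{eq:nondeg}
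\E\int|d_0|\gtrsim\|u\|_1.
\end{equation}

\section{Growth of a cohomology class}\label{sec:growth}

We now prove Proposition \ref{prop:step}. Write $\Sigma_ku=\sum_{j<k}u\circ\tau^j$.

\subsection{Upper bound}

Call $x\in\Omega$ \emph{exceptional} if it starts a fresh orbit segment with
$k\le T^2$ steps and $|\Sigma_ku(x)|>K^C\sqrt k\,\|u\|_\infty$. If $C$ is large,
\eqref{eq:mart} and Azuma's inequality bound the expected measure of these points by
$g^{-5}$. So with high probability the environment is good, and the points that meet
an exceptional point within $T^2$ steps have measure at most $g^{-3}$.

At time $0$, a box at time $t_2$ has length $rT$ and height $r/T$. Since $r/T$ is
much larger than $g^{-3}$, one of its leaves crosses it without meeting an
exceptional point. This takes $\lesssim T$ steps. By Lemma \ref{lem:fresh}, $\Phi$
varies by $\lesssim\sqrt T\|u\|_\infty$ along this leaf. Each vertical segment of the
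box meets $\lesssim1$ bands, so the same bound holds on the whole box.

Let $\gamma$ be a closed geodesic of $X_{t_2}$, of length $\lambda$, with
$v(\gamma)\ne0$. Then $\lambda\ge1/K$. By Lemma \ref{lem:thick} and (a), some box is
joined to its image under $\gamma$ by a chain of $\lesssim\lambda$ overlapping boxes.
Hence $|v(\gamma)|\lesssim\lambda\sqrt T\|u\|_\infty$. With \eqref{eq:harm} this
proves (i).

\subsection{Lower bound}

Put $W_t=\max_{j=0,\dots,t}\|v\|_{1,X_j}$. By \eqref{eq:L1} it is enough to show that
$W_t\gtrsim e^{t/2}\|u\|_1$ with high probability, for $t=t_1$ or for $t=t_2$. The
next lemma says that if $W_t$ is small, then $u$ is almost a coboundary for $\tau$.

\begin{lemma}\label{lem:pot}
In a good environment, for each integer $0\le t\le t_2$ there is a function $f$ on
$\Omega$ with
$$\|f\|_{L^1}\lesssim W_t+\|u\|_1,\qquad
\|f^*-f\|_{L^1}+\|f\circ\iota-f\|_{L^1}\le Ce^{-t}W_t.$$
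\end{lemma}

\begin{proof}
For $j\le t$ let $\Phi_j$ be a primitive on $\tilde X$ of a smooth form representing
$v$, whose $L^1$ norm on $X_j$ is at most $2W_t$. The differences $\Phi-\Phi_0$ and
$\Phi_j-\Phi_{j+1}$ are functions on $X$. Apply (e) to them, at times $0$ and $j$
respectively. After adding constants to the $\Phi_j$ we get
$\int_X|\Phi-\Phi_t|\lesssim W_t+\|u\|_1$.

Let $f$ be the restriction of $\Phi-\Phi_t$ to $\Omega$. In the coordinates of $X$ we
have $\int|\partial_x\Phi_t|\le2e^{-t}W_t$, which gives the second bound. For the
first, compare $f(x)$ with the mean of $\Phi-\Phi_t$ on the unit horizontal segment
issued from $x$. These segments cover each point $\lesssim1$ times.
\end{proof}

We distinguish two cases, which depend only on the frozen data.

\subsubsection{Spread-out classes}

Suppose that $\|u\|_\infty\le T^{-1/2}\|u\|_1$, and let $N=\lfloor e^{t_1}\rfloor$.

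For the chain put
$Y=\sum_{j<N}(\operatorname{sgn}d_j-\E[\operatorname{sgn}d_j\mid x_j])$.
Orthogonality of martingale increments gives $\E\int M_NY=N\,\E\int|d_0|$. By Azuma's
inequality, $|Y|\le\Lambda\sqrt N$ outside a set of mass $g^{-10}$. So
\eqref{eq:nondeg} and \eqref{eq:mart} give
\begin{equation}\label{eq:chain}
\E\int\Bigl|\sum_{j<N}u(x_j)\Bigr|\gtrsim\sqrt N\,\|u\|_1.
\end{equation}

An orbit segment with $N$ steps which is not fresh visits a scatterer lying on a cycle
of one or two bands of length at most $2NL$. By Proposition \ref{prop:count} with
$m=0$, the unconditional expected number of such cycles is at most $e^{Ct_1^2}$. By
Markov's inequality we may therefore assume, for our frozen data, that the segments
which are not fresh have expected mass at most $e^{Ct_1^2}$. Their mass for the chain
is the same. Since $t_1^2=o(t_2)$, they contribute at most $\|u\|_1$ to
\eqref{eq:chain}. Thus the variable
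$$J=\int_\Omega\mathbf 1_{\mathrm{fresh}}\,|\Sigma_Nu|$$
satisfies $\E J\gtrsim\sqrt N\|u\|_1$.

Let $J_i$ be the contribution of the points $x$ for which one of
$\tau x,\dots,\tau^Nx$ lies in $\Omega_i$. Then $J-J_i$ does not depend on $\xi_i$.
Also $J_i\le24N^2\|u\|_\infty$ and $\sum_iJ_i\le NJ$. The Efron--Stein inequality
gives
$$\operatorname{Var}J\le\sum_i\E J_i^2\le24N^3\|u\|_\infty\,\E J\le T^{-1/3}(\E J)^2.$$
So $J\gtrsim\sqrt N\|u\|_1$ with high probability. On the other hand, Lemma
\ref{lem:pot} gives $\|\Sigma_Nu\|_{L^1}\lesssim W_{t_1}+\|u\|_1$. Hence
$W_{t_1}\gtrsim\sqrt N\|u\|_1$, as required.

\subsubsection{Concentrated classes}

When $u$ is concentrated, a few $\xi_i$ have a large influence and the variance bound
is no longer useful. We vary one $\xi_i$ at a time instead.

\begin{lemma}\label{lem:rigid}
Let the $i$-th scatterer be an active pair, and fix all $\xi_k$ with $k\ne i$. Let $E$
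be a set of values of $\xi=\xi_i$ giving good environments, with $|E|\gtrsim1$.
Suppose that for each $\xi\in E$ there is a function $f_\xi$ with
$$\|f_\xi\|_{L^1}\le T\varepsilon,\qquad
\|f_\xi^*-f_\xi\|_{L^1}+\|f_\xi\circ\iota_\xi-f_\xi\|_{L^1}\le\varepsilon.$$
Then $\inf_c\int_{I_i}|f_\xi-c|\lesssim\varepsilon$ for some $\xi\in E$.
\end{lemma}

\begin{proof}
Write $\approx$ for equality up to $\lesssim\varepsilon$ in $L^1$.

\emph{Returns.} Let $\mathcal R\subset\Omega_i$ be the set of points whose leaf comes
back to the scatterer within length $2TL$. Let $\beta$ send such a point to its point
of return. The involution $\beta$ does not depend on $\xi$. It is given by bands of the
section $A\cup B$, and by (b) there are boundedly many of them.

The $\tau$-orbits of the points of $\Omega_i$, stopped before they return, are
disjoint. Summing the errors along them shows that $f_\xi\circ\beta-f_\xi$ is
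$\approx$ constant on each side of each of these bands, with constants independent of
$\xi$.

The sets $\tau^k(\Omega_i\setminus\mathcal R)$, for $0\le k<T$, are disjoint and
independent of $\xi$. Given $\xi,\xi'\in E$, the integral of $|f_\xi-f_{\xi'}|$ over
one of them is at most $2\varepsilon$. Summing the errors again gives
\begin{equation}\label{eq:exit}
f_\xi\approx f_{\xi'}\quad\text{on }\Omega_i\setminus\mathcal R.
\end{equation}

\emph{Routes.} A \emph{route} is an orbit under the two involutions $\iota_\xi$ and
$\beta$. By (c), for $\xi\in E$ a route has $\lesssim1$ points, and its two ends lie
outside $\mathcal R$.

Extend the coordinates of \eqref{eq:glue} to all the intervals of $\Omega_i$,
compatibly with the boundary orientation. Piecewise we have
$$\beta(y)=b-y,\qquad\iota_\xi(y)=b+\kappa\xi-y,$$
with various constants $b$. Here $\kappa=1$ if the leaf crosses the path joining the
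two centres through the spacer, and $\kappa=0$ otherwise. The sign is the same on $A$
and on $B$ because the two legs point in opposite directions. On the zone $\kappa=1$.

The endpoints of the pieces are called \emph{breakpoints}. There are boundedly many.
They have the form $b+\kappa'\xi$ with $\kappa'\in\{0,\frac12,1\}$, except for two
with $\kappa'=-\frac12$. These two are the centres of $A$ and $B$ seen from their
\emph{back} sectors, the sectors which are not bounded by the leg carrying the spacer.

We claim that the leaf along a route cannot leave a star through a back sector, cross
the zone, and then reach a star through a back sector. Suppose it does, and lift it.
By (b), the lifts of the scatterer that it meets are translates under a cyclic group.
Let $\mathcal H\subset\tree$ be the convex hull of all the translates of the spacer
under this group.

If both end stars are lifts of $A$, then the orbit of $A$ lies in three directions from
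$A$, which is impossible for a cyclic group. So one end star is a lift of $B$. Then
neither $A$ nor $B$ is an extreme point of $\mathcal H$, so $\mathcal H$ is the axis of
a translation. At lifts of $A$ this axis uses the sectors $1$ and $2$, so both end stars
are lifts of $B$. Their back sectors face each other along the axis, which is impossible
for translates. This proves the claim.

Suppose now that both halves of a route through the zone come within $\eta_1$ of a
breakpoint. Taking the first such breakpoint on each half gives an inequality
$$|(m+\kappa'+\kappa'')\xi-b|\le2\eta_1,$$
where $m\ge1$ counts the crossings with $\kappa=1$ between them. By the claim, the
coefficient of $\xi$ is at least $1/2$. The number $b$ is an integer combination of
boundedly many fixed numbers, with coefficients $\lesssim1$. So the set of $\xi\in E$
for which this happens has measure $\lesssim\eta_1$.

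\emph{Conclusion.} Choose $\eta_1\gtrsim1$ so small that this set is less than half of
$E$. By the pigeonhole principle, the rest of $E$ contains a set $E_1$ with
$|E_1|\gtrsim1$ and diameter at most $\eta_1/K^C$, for a large $C$. Fix $\xi\in E_1$.

Take $y\in I_i$. One half of its route carries the $\eta_1$-neighbourhood of $y$
isometrically to the $\eta_1$-neighbourhood of a point $y_0$, disjoint from
$\mathcal R$. We show that $f_\xi$ is $\approx$ constant on a neighbourhood of size
$\gtrsim1$ of each point $y_1$ with $|y_1-y_0|\le\eta_1/2$.

For all $\xi'\in E_1$, the route from $y_1$ crosses the active leg before it comes
within $\eta_1/4$ of a breakpoint. After that crossing, its position relative to each
breakpoint moves with speed at least $1/2$ as $\xi'$ varies. Arguing as above, we find
$\eta_2\gtrsim1$ and a compact set $E_2\subset E_1$, with $|E_2|\gtrsim1$ and diameter
at most $\eta_2/K^C$, on which the route stays $\eta_2$ away from all breakpoints.

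For $\xi'\in E_2$ the whole route acts near $y_1$ by $z\mapsto b+m\xi'-z$, with fixed
$b$ and fixed $m\ge1$. By \eqref{eq:exit},
$$f_\xi(z)\approx f_\xi(b+m\xi'-z)+c\qquad(|z-y_1|\le\eta_2/2),$$
with $c$ independent of $\xi'$. So near $y_1$ the function $f_\xi$ is $\approx$
invariant under the translations in $\Delta=m(E_2-E_2)$.

Raikov's inequality \cite{Rai} states that $|U+V|\ge\min(1,|U|+|V|)$ for nonempty
compact $U,V\subset\R/\Z$. Apply it modulo $\max\Delta$. It shows that every number of
absolute value at most $\eta_2/10$ is a sum of $\lesssim1$ elements of $\Delta$. We can
order them so that the partial sums stay in $[-\eta_2/5,\eta_2/5]$. Averaging over these
translations shows that $f_\xi$ is $\approx$ constant within $\eta_2/20$ of $y_1$.

Chaining, $f_\xi$ is $\approx$ constant near $y_0$, hence near $y$, hence on each side
of the zone. The two constants agree because $f_\xi\circ\iota_\xi\approx f_\xi$.
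\end{proof}

Suppose now that $\|u\|_\infty>T^{-1/2}\|u\|_1$. By \eqref{eq:harm},
\begin{equation}\label{eq:peak}
|v(\gamma_0)|\gtrsim T^{-1/2}\|u\|_1.
\end{equation}
Let $\mathcal E$ be the set of good environments in which
$W_{t_2}\le K^{-C_1}\sqrt T\|u\|_1$, with $C_1$ to be chosen. We show that
$\Prob(\mathcal E)\le1/\Lambda$. On $\mathcal E$, Lemma \ref{lem:pot} provides a
measurable choice of functions $f$ as in Lemma \ref{lem:rigid}, with
$$\varepsilon=K^{C-C_1}T^{-1/2}\|u\|_1.$$
None of the implicit constants below depends on $C_1$.

Let $\delta_i$ be the distance in $X_{j_0}$ from the $i$-th scatterer to the union of
the bands and scatterers of $\gamma_0$. Let $U$ consist of the scatterers of $\gamma_0$
and of those $i$ for which $\#\{k:\delta_k\le\delta_i\}\le M$. We choose $M\lesssim1$ so
that, in every good environment, $U$ contains $U(e)$ for all edges $e$ of $\gamma_0$.

In every environment $|U|\le M'$, for some $M'\lesssim1$. Moreover the event
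$\{i\in U\}$ does not depend on $\xi_i$, because the complement of the $i$-th scatterer
does not.

Let $\mathcal E_i\subset\mathcal E$ be the event that
$\inf_c\int_{I_i}|f-c|>K^C\varepsilon$. If $C$ is large, Lemma \ref{lem:rigid} shows
that $\mathcal E_i$ has probability at most $1/(\Lambda M')$, conditionally on all
$\xi_k$ with $k\ne i$. Therefore
$$\sum_i\Prob(\mathcal E_i\cap\{i\in U\})\le\frac{\E|U|}{\Lambda M'}\le\frac1\Lambda.$$

If $\Prob(\mathcal E)>1/\Lambda$, then some environment in $\mathcal E$ avoids
$\mathcal E_i$ for all $i\in U$. In that environment, sum Lemma \ref{lem:detect} along
$\gamma_0$. The means $\bar f_i$ cancel, and we get $|v(\gamma_0)|\lesssim\varepsilon$.
For large $C_1$ this contradicts \eqref{eq:peak}. This proves (ii), and completes the
proof of Proposition \ref{prop:step}.

\section{Some remarks}\label{sec:remarks}

Some restriction on $p$ is necessary, since for fixed $n$ the rate tends to $0$ as
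$p\to\infty$ by \cite{CMS}. We have only treated fixed $p$. When $p$ is proportional to
$n$, one expects leaves to turn back at poles so often that Lemma \ref{lem:fresh} fails,
and we do not know the limit.

We do not expect the error term $(\log g)^{-1/5}$ to be sharp. The conjecture of
\cite{KZ} for Abelian strata is not proved here: both the count and the gluing rule
\eqref{eq:glue} use simple zeros of a quadratic differential.

\appendix
\section{Counting diagrams}

We prove Proposition \ref{prop:count}. By Lemma \ref{lem:coord},
$Z_{g,p}\,\E\mathcal N$ is a sum of integrals of $e^{-w\cdot\ell}$ over ribbon graphs $G$
with $3F$ null corners and $k$ chosen edges. We transform it into sums of the kind
evaluated in Lemma \ref{lem:mass}.

Graphs are counted with weight $1/|\operatorname{Aut}|$. Each transformation is injective
once some additional data are recorded, and costs a factor at most $\Theta$. We let the
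constant in $\Theta$ grow from step to step. Put $s'=s+C$. Throughout, the total width
satisfies $|w|\le Cn$. The number of vertices changes by $O(n)$, so the normalisations of
$d\ell$ cost only $2^{O(n)}$. Note that $G$ has no loop edge, since a loop would bound a
face with a single corner.

\subsection{Cutting}

Take a spanning tree of $G$, rooted at a vertex which is not a tip. Assign to each tip
its edge towards the root. On these edges the forms $2a_c$ of the null corners have a
triangular matrix with diagonal entries $\pm1$. So they are independent, and the measure
in Lemma \ref{lem:coord} is $\prod\delta(a_c)$ times the measure on $\mathcal C(G)$.

For a connected diagram we can take this tree disjoint from the $F-1$ bands of a spanning
tree of the diagram. The lengths of these bands are then independent of the null corners.
If $F=1$, the same holds for the length of any one band. To prove the last assertion of
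the proposition, we fix these lengths, bound the integral uniformly in their values, and
integrate them over $[0,s]$ at the end.

Cut each chosen edge $e$ into two edges ending at new univalent vertices. Both get the
length $\ell_e$. One gets the width $w_e+1/s'$, and the other a width in $[1/s',2/s']$,
over which we average. We record how the new vertices were matched. The area grows by at
most $3k$, and all faces now have perimeter at least $1/s'$. The components of the new
graph correspond to the complementary components of the diagram.

\subsection{Removing the equations}

The vector $\ell$ satisfies $O(n)$ independent affine equations whose linear parts are
integral. They come from the null corners, the equality of the two halves of each cut
edge, and the fixed lengths if any. Choose edges on which these equations have a nonzero
maximal minor. Add $4$ to every length, and a further amount in $[0,1]$ to each chosen
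edge.

This map takes values in the cone, is injective, has Jacobian at least $1$, and increases
the area by at most $Cn$. So we may integrate over the whole cone. The formerly null
corners are now \emph{small}, meaning at most $3$.

We must also forget which corners were null. There are at most $\mathsf n^{3F}$ choices,
where $\mathsf n$ is the number of small corners at trivalent vertices. Call a tuple of
such corners \emph{separated} if their mutual distances in the graph are at least $5$.
Either $\mathsf n\le CF$, which costs at most $\Theta$, or $\mathsf n^{3F}$ is at most
$2^{3F}$ times the number of separated $3F$-tuples of small corners.

For a separated tuple $\mathsf A$, let $\psi_{\mathsf A}$ be $1$ on the edges adjacent to
its corners and $2$ on all other edges. This vector lies in the cone. Its corners are $0$
on $\mathsf A$, and $1$ at distance $5$ or more from $\mathsf A$. They are at least $1/2$
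at the far end of the edge opposite to a corner of $\mathsf A$.

Add $6\psi_{\mathsf A}$ to $\ell$, and add $2a_c$ to the edge opposite to each
$c\in\mathsf A$. We stay in the cone, and the corners of $\mathsf A$ become null. Hence
$$\int\mathbf 1_{\{\mathsf A\text{ small}\}}\,e^{-w\cdot\ell}\,d\ell
\le e^{Cn}\mu(\mathsf A),\qquad
\mu(\mathsf A)=\int\prod_{c\in\mathsf A}\delta(a_c)\,e^{-w\cdot\ell}\,d\ell.$$

Next, if $(\mathsf A,c)$ is separated and null, add $t\psi_{\mathsf A}$ with
$0\le t\le1/n$. From the result we recover $c$ and $t$, as the smallest corner at a
trivalent vertex at distance at least $5$ from $\mathsf A$. Thus
$$\sum_c\mu(\mathsf A,c)\le Cn\,\mu(\mathsf A).$$
Iterating $3F$ times removes all marked corners, at a cost $(Cn)^{3F}$. In these
inequalities we carry along the upper bound on the lengths of the cut edges. It increases
by at most $C$ in total, so it remains at most $s'$.

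\subsection{Pruning}

Consider a complementary component of largest complexity $\chi_1$. Then
$\chi_1\ge\chi_0/(2n+2)$, so $\chi_1\ge1$. In the corresponding graph, delete the new
univalent vertices and, repeatedly, those created by deletion. Then merge the edges at
bivalent vertices. The result $G_1$ has $2\chi_1$ vertices.

By the triangle inequalities, the deleted edges have length at most $2ks'$, and the
lengths along a merged chain differ by at most $2ks'$. Give the merged edge the least of
these lengths and the sum of the widths. The area does not increase.

The shapes of the deleted trees, their widths, and the $O(n)$ forgotten lengths cost at
most $\Theta$. Each tree is attached at a point on the boundary of a face. Summing and
integrating over this point costs the perimeter $b_i\le Cn$ of that face. A face with no
tree is a face of $G$, so it has $b_i\ge3$. The total cost is therefore at most
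$\Theta\prod b_i$, where the product is over all faces of $G_1$.

The new lengths may have left the cone. The corners at the ends of merged edges are only
known to be at least $-Cns'$. We repair them using closed walks of small width.

Fix an oriented edge $e_0$. Call a non-backtracking path $e_0,\dots,e_i$ \emph{light} if
$w_{e_j}\le10|w|(2/3)^j$ for all $j\le i$, and let $N_i$ be the number of such paths. If
they end at distinct trivalent vertices, then
$$N_{i+1}\ge2N_i-\tfrac15(3/2)^{i+1}.$$
As long as this continues we have $N_i\ge(3/2)^i$, so it must stop. Either a light path
ends at a univalent vertex, or two light paths of equal length end at the same vertex.

In both cases we obtain a walk that leaves along $e_0$, returns along $e_0$, and
backtracks only at univalent vertices. Joining the walks for the two edges of a corner
gives a closed walk through that corner. Let $\psi$ be the sum of the edge multiplicities
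of these walks, over the $O(n)$ corners to be repaired. Then $\psi\in\mathcal C(G_1)$, and
its corners are at least $1$ wherever a repair is needed.

Let $S=n^2s'$. Divide by $S$ the width of every edge that occurs among the first
$\lceil3\log S\rceil$ edges of these light paths, and call the result $w'$. This does not
increase the area. Recording these edges costs $2^{Cn\log S}$, the Jacobian costs
$S^{Cn\log S}$, and each $b_i$ shrinks by a factor at most $S$. All of this is at most
$\Theta$.

Now $w'\cdot\psi\le Cn^2/S$. Adding $Cns'\psi$ to $\ell$ therefore brings it back into
the cone, and increases the area by at most $Cn$.

\subsection{Summation}

Apply Lemma \ref{lem:mass} to each component. The integrals over the perimeters are at
most $\Theta$. For $G_1$ this is due to the factor $\prod b_i$, and for the other
components to the bounds $1/s'\le b_i\le Cn$. The numbers of faces and univalent vertices
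of the components, and their labellings, can be chosen in at most $\Theta$ ways.

Write $\chi_1=\chi_0-j$, so that $j\ge m$. Let the other components have $2\chi_i$
vertices. Each $\chi_i$ is the complexity of the component plus its number of new
univalent vertices. Hence
$$\sum_{i\ge2}\chi_i\le j+2n,\qquad\chi_i\le\chi_1+2n,\qquad
\sum_{i\ge1}\chi_i=\chi_0+O(n).$$
Given $j$, there are at most $(|j|+2n)^{Cn}$ possibilities for the $\chi_i$, and they
determine the genera. By \eqref{eq:Z} and the log-convexity of the factorial, a value
$j\ge0$ contributes to $\E\mathcal N$ at most
$$\Theta\,(j+2n)^{Cn}\binom{\chi_0}{\min(j,\lfloor\chi_0/2\rfloor)}^{-1}.$$
The value $j=-1$ contributes at most $\Theta\chi_0$.

The binomial coefficient at least doubles at each step up to $j=\chi_0/3-1$, and
$m\le\chi_0/4$. So the sum over $j\ge m$ is at most $\Theta$ times the bound for its first
term. Since $\binom{\chi_0}m\ge(\chi_0/m)^m$ for $m\ge1$, this proves Proposition
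\ref{prop:count}. \qed

\end{document}
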